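\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Bus}{\mathfrak{B}}
\newcommand{\tw}{\tilde{t}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{Def}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Infinitely many geodesics in every dimension]{Infinitely many infinite geodesics from every vertex, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In first-passage percolation on $\Z^d$, the number of infinite geodesics that start at the origin has long been conjectured to be infinite. Nakajima showed that it is almost surely constant when the weight distribution is useful and has an exponential moment. We prove that it is almost surely infinite, for every $d\ge2$ and every useful distribution, with no moment assumption. This covers all continuous distributions. The main step is to show that the limit shape has no vertex, and hence is not a polytope.
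\end{abstract}

\maketitle

\section{Introduction}
First-passage percolation, a model due to Hammersley and Welsh, makes $\Z^d$ a random metric space by giving independent random lengths to its edges. By compactness, at least one infinite geodesic leaves the origin. Newman \cite{New95} found infinitely many under a curvature hypothesis on the limit shape. Without such a hypothesis, two geodesics were obtained in \cite{HP98,GM05,Hof05}. Hoffman \cite{Hof08} obtained four in the plane, by relating the number of geodesics to the number of sides of the limit shape. For certain planar distributions with a large atom at the bottom of the support, the number is infinite \cite{DH13,AD13}. We refer to \cite{50} for a survey. Ahlberg and Hoffman \cite{AH16} proved that the number is deterministic for continuous distributions in the plane. Nakajima \cite{Nak18} extended this to all dimensions and to useful distributions with an exponential moment, leaving its value open.

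Recently OpenAI \cite{OAI26} proved that the planar limit shape is differentiable for Gamma weights. By \cite{Hof08}, this gives infinitely many geodesics for those weights when $d=2$. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS26} carried the argument over to planar last-passage percolation with general weights, under moment conditions. For $d\ge3$ we know of no useful distribution for which the number of geodesics had been shown to be infinite, or the limit shape not to be a polytope. We prove both statements for all useful distributions in all dimensions.

\subsection{Setting}
Let $d\ge2$. The nearest-neighbor edges of $\Z^d$ carry independent weights $\tau=\{\tau_e\}$ with a common distribution $F$ on $[0,\infty)$. For a path $\gamma$ and vertices $x,y$, put
$$t(\gamma)=\sum_{e\in\gamma}\tau_e,\qquad t(x,y)=\inf_{\gamma:x\to y}t(\gamma).$$
A self-avoiding path attaining the infimum is \emph{optimal}. An \emph{infinite geodesic} is an infinite path $\Gamma=(\Gamma[0],\Gamma[1],\dots)$ whose finite sub-paths are optimal, and $\I(v)$ is the set of those with $\Gamma[0]=v$. As in \cite{Nak18}, two infinite geodesics are \emph{distinct} if they share only finitely many vertices. Let $\mathcal N_v\in\N\cup\{\infty\}$ be the largest size of a family of pairwise distinct elements of $\I(v)$. Define $\mathcal N$ in the same way with arbitrary starting points.

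For $\Gamma\in\I(v)$, the sequence $t(x,\Gamma[i])-t(v,\Gamma[i])$ is bounded and non-increasing in $i$. Hence the \emph{Busemann function}
$$b_\Gamma(x)=\lim_{i\to\infty}\big(t(x,\Gamma[i])-t(0,\Gamma[i])\big)$$
exists. Let $\Bus_v=\{b_\Gamma\mid\Gamma\in\I(v)\}$. Geodesics with different Busemann functions are distinct, so $\mathcal N_v=\mathcal N=\infty$ whenever $\Bus_v$ is infinite.

For every $F$ and $x\in\R^d$, the ratio $t(0,\lfloor nx\rfloor)/n$ converges in probability to a constant $\mu(x)$. The function $\mu$ is a norm when $F(\{0\})$ is less than the bond percolation threshold $p_c(d)$ \cite{CD81,Kes86,CT16}. The \emph{limit shape} is $\mathbb B=\{x\mid\mu(x)\le1\}$. For $u\in\partial\mathbb B$ let
$$\partial\mu(u)=\{h\in\R^d\mid h\cdot u=1,\ h\cdot x\le\mu(x)\text{ for all }x\}.$$
This is a compact convex set of dimension at most $d-1$. We call $u$ a \emph{vertex} of $\mathbb B$ if the dimension is $d-1$. Every extreme point of a polytope is a vertex in this sense.

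\subsection{Main results}
\begin{Def}
Let $F^-$ be the minimum of the support of $F$, and let $\vec p_c(d)$ be the threshold of oriented bond percolation. We call $F$ \emph{useful} if either $F^-=0$ and $F(\{0\})<p_c(d)$, or $F^->0$ and $F(\{F^-\})<\vec p_c(d)$.
\end{Def}
Every continuous distribution is useful.

\begin{thm}\label{thm:main}
Let $d\ge2$ and let $F$ be useful. Almost surely, $\Bus_v$ is infinite for every $v\in\Z^d$. In particular,
$$\mathcal N_v=\mathcal N=\infty\quad\text{for every }v\in\Z^d.$$
\end{thm}

\begin{thm}\label{thm:shape}
Let $d\ge2$ and let $F$ be useful. Then $\mathbb B$ has no vertex. In particular, it is not a polytope.
\end{thm}

\begin{cor}\label{cor}
Under the same assumptions, $\mathbb B$ has uncountably many extreme points, and $\mu$ is differentiable at $(1,0,\dots,0)$ and at $(1,\dots,1)$. If $d=2$, then $\mu$ is differentiable away from $0$.
\end{cor}

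\begin{remark}
The main theorem of \cite{Nak18} is the identity $\mathcal N_v=\mathcal N$ under an additional exponential moment. Theorem~\ref{thm:main} removes that assumption and determines the value. We do not use the result of \cite{Nak18}, but Section~\ref{sec:resample} adapts its resampling argument.
\end{remark}

\begin{remark}
Three devices in the proof of Theorem~\ref{thm:shape} are due, in the plane, to \cite{OAI26}. They are independent parallel trials joined with the help of an extremal supporting functional, a change of measure in a tube, and a count of path pieces by the van den Berg--Kesten inequality. That the Gamma law is inessential was observed in \cite{JRS26}. A later improvement of \cite{OAI26} is mentioned in \cite{CGM26}; we have not seen it, and we claim no priority for $d=2$. Here the nested grids of \cite{OAI26} are replaced by Lemma~\ref{lem:gain} and the induction in Lemma~\ref{lem:boot}, which work in any dimension and need no moments. For $d\ge3$, Theorem~\ref{thm:shape} is weaker than differentiability, since it does not exclude ridges.
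\end{remark}

\subsection{Notation and terminology}
\begin{itemize}
\item $|x|$ is the $\ell^1$ norm, $\lfloor x\rfloor$ is the coordinatewise integer part, and $\sharp$ denotes cardinality.
\item The constants $c,C>0$, and those implicit in $O(\cdot)$, may change from line to line. Unless stated otherwise, they depend only on $d$, $F$ and the coordinates chosen in Section~\ref{sec:shape}.
\item A useful $F$ is not a point mass. We fix $\alpha_1<\alpha_2$ with $p_1=\P(\tau_e\le\alpha_1)>0$ and $\P(\tau_e>\alpha_2)>0$, and put $\delta=\alpha_2-\alpha_1$. An edge is \emph{heavy} if $\tau_e>\alpha_2$.
\item The probability space is complete. An event asserting the existence of finitely many infinite geodesics with Borel properties is analytic, hence measurable. This applies to all the counts of Busemann functions below.
\end{itemize}

\section{Proof}
\subsection{Heuristic}
This subsection is only a guide to the proof. Suppose that $u$ is a vertex of $\mathbb B$. Call a tube in direction $u$, of length $\ell$ and width $w$, admissible if with a fixed positive probability it can be crossed in time $\ell+w$.

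Measure passage times relative to a functional $h$ on the boundary of $\partial\mu(u)$. One can then move from a tube to a fresh parallel tube at almost no cost. If a large saving were available in a tube with positive probability, we could search many tubes, collect the savings, and beat the time constant. So admissibility rules out savings larger than $C_0w$, even in a tube enlarged by a factor $K$. It is essential that $C_0$ does not depend on $K$.

At a vertex, every transverse displacement has a linear cost, and such small savings cannot pay for it. A long geodesic must therefore run mostly along tubes of length $K\ell$ and width $Aw$, where $A$ does not depend on $K$. These tubes are admissible in turn. By iteration we reach admissible tubes of length $w^{d+2}$. In so thin a tube a slight change of measure produces a saving of order $w^{3/2}$, which is a contradiction.

For Theorem~\ref{thm:main}, a resampling argument shows that all the finite sets among the $\Bus_v$ coincide. The elements of this common set are then asymptotically linear by the ergodic theorem, and $\mu$ is the maximum of their linear parts. This would make $\mathbb B$ a polytope.

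\subsection{Preliminaries}
From now on $F$ is useful. We use three known results.

\smallskip\noindent(K) \cite[Proposition 5.8]{Kes86}. The probability that some self-avoiding path from $0$ has at least $n$ edges and passage time less than $cn$ is at most $Ce^{-cn}$. In particular, almost surely optimal paths exist, and $t(0,x)\to\infty$ as $|x|\to\infty$.

\smallskip\noindent(J) There is $\beta>0$ such that, for all $x\in\Z^d$,
$$\P(\text{some optimal path from $0$ to $x$ has fewer than $\beta|x|$ heavy edges})\le Ce^{-c|x|}.$$
This is \cite[Theorem 2.3]{AV15} for unbounded support, and \cite[Theorem 1.4]{Jac1} with a one-edge pattern for bounded support. Neither needs a moment assumption; see also \cite{Jac2}.

\smallskip\noindent(BK) \cite{BK85,AGH18}. Given finitely many events, each depending on finitely many weights, the probability that they are certified by pairwise disjoint sets of edges is at most the product of their probabilities.

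\smallskip
Since $t$ need not be integrable, we regularize it as in \cite{CT16}. Fix a large $M$, and let $\CC$ be the vertex set of the infinite cluster of edges with $\tau_e\le M$. Let $\tilde x$ be the point of $\CC$ nearest to $x$, with ties broken lexicographically. Put $\tw(x,y)=t(\tilde x,\tilde y)$. This is a stationary pseudometric on $\Z^d$.

\begin{lem}\label{lem:reg}
If $M$ is large, there are identically distributed random variables $R_x$, $x\in\Z^d$, such that the following hold.
\begin{enumerate}
\item[(i)] $|x-\tilde x|\le R_x$ and $\tw(x,y)\le t(x,y)+R_x+R_y$.
\item[(ii)] $\P(R_0>r)\le Ce^{-cr}$ for $r\ge0$, and $\P(\tw(0,x)>Cr)\le Ce^{-cr}$ for $r\ge|x|$.
\item[(iii)] $\E\,\tw(0,x)\ge\mu(x)$, and $\E|\tw(0,x)-\mu(x)|=o(|x|)$.
\item[(iv)] For each $\e>0$, $\max_{|x|\le n}\P(\tw(0,x)>\mu(x)+\e n)$ decays faster than any power of $n$.
\item[(v)] There is $C_*\in\N$ such that almost surely, for all large $k$, every optimal path from $0$ to a point $x$ with $|x|\le k$ has fewer than $C_*k$ edges.
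\end{enumerate}
\end{lem}
The proof is given in the Appendix.

\subsection{Proof of Theorem~\ref{thm:shape}}\label{sec:shape}
Suppose that $u$ is a vertex. Choose $h_0$ in the relative interior of $\partial\mu(u)$, and a basis $f_1,\dots,f_{d-1}$ of $u^\perp$ so short that $h_0\pm f_i\in\partial\mu(u)$ for all $i$. Put
$$s(x)=h_0\cdot x,\qquad \pi_i(x)=f_i\cdot x,\qquad \|\pi(x)\|=\max_i|\pi_i(x)|.$$
Then $(s,\pi_1,\dots,\pi_{d-1})$ are linear coordinates on $\R^d$, in which $u=(1,0,\dots,0)$. Let
$$Q(\ell,w)=\{x\in\R^d\mid |s(x)|\le\ell,\ \|\pi(x)\|\le w\}.$$

For each $i$ and each sign, take the largest $\kappa\ge1$ with $h_0\pm\kappa f_i\in\partial\mu(u)$. Let $\mathcal H$ be the set of the $2(d-1)$ vectors $h_0\pm\kappa f_i$ obtained in this way. Then
\begin{gather}
\max_{h\in\mathcal H}h\cdot x\ge s(x)+\|\pi(x)\|\quad\text{for all }x\in\R^d,\label{eq:H1}\\
\inf\{\mu(z)-h\cdot z\mid \|\pi(z)\|=1\}=0\quad\text{for all }h\in\mathcal H.\label{eq:H2}
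\end{gather}
Indeed, if the infimum were $\e>0$, then $\mu(x)\ge h\cdot x+\e\|\pi(x)\|$ for all $x$, and $\kappa$ could be increased.

The \emph{excess} of a path $\gamma$ from $x$ to $y$ is
$$D(\gamma)=t(\gamma)-s(y-x).$$
It is additive under concatenation, and the excess of a single edge is at least $-C$. Define $p_0$ by $2p_0=(4\cdot9^d)^{-12}$.

\begin{Def}
An \emph{$(r,w)$-crossing} is a path $\gamma\subset Q(r+w,w)$ from $Q(w,w)$ to $ru+Q(w,w)$ with $t(\gamma)\le r+w$. A pair $(\ell,w)$ is \emph{admissible} if, for every $r\in[0,\ell]$, an $(r,w)$-crossing exists with probability at least $p_0$.
\end{Def}
For $r\le w$ the one-point path $\{0\}$ is an $(r,w)$-crossing. So $(w,w)$ is admissible.

\begin{lem}\label{lem:gain}
There is $C_0\ge1$ with the following property. Let $\G(K,\ell,w)$ be the event that every path $\gamma\subset Q(K\ell,Kw)$, from $x$ to $y$ say, satisfies
$$D(\gamma)\ge\|\pi(y-x)\|-C_0w.$$
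Let $K\ge1$ and $q\in(0,1)$, and let $w$ be sufficiently large depending on $K$ and $q$. If $(\ell,w)$ is admissible and $w\le\ell\le w^{d+2}$, then $\P(\G(K,\ell,w)^c)\le q$.
\end{lem}

\begin{proof}
The constant $C_0$ is chosen in Step 3. Suppose that $\P(\G(K,\ell,w)^c)>q$. In this proof the constants in $O(\cdot)$ do not depend on $K$, $q$ or $C_0$.

\smallskip
\underline{Step 1}: Locating the endpoints.
Let $P=\{x\mid 0\le s(x)\le\ell,\ \|\pi(x)\|\le w\}$. For large $w$, the box $Q(K\ell,Kw)$ is covered by at most $CK^d$ translates of $P$ by points of $\Z^d\cap Q(2K\ell,2Kw)$. The same is true of $-P$. By \eqref{eq:H1} and a union bound, there are $h\in\mathcal H$ and two such points $x_0,y_0$ for which the following event has probability at least $q_1=q_1(K,q)>0$:
\begin{equation}\label{eq:fast}
\begin{gathered}
\text{some path $\gamma\subset Q(K\ell,Kw)$, from $x\in x_0+P$ to $y\in y_0-P$,}\\
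\text{satisfies $t(\gamma)\le h\cdot(y-x)-C_0w$.}
\end{gathered}
\end{equation}
Put $\Delta=y_0-x_0$ and $q_2=q_1p_0^2$. Note that $\|\pi(\Delta)\|\le4Kw$. By scaling and rounding a vector given by \eqref{eq:H2}, we find $z\in\Z^d$ with
$$\|\pi(z)\|\ge20Kw,\qquad \mu(z)\le h\cdot z+q_2w/2,\qquad |z|\le\Lambda w,$$
where $\Lambda=\Lambda(K,q)$.

\smallskip
\underline{Step 2}: Trials.
A trial based at $\zeta\in\Z^d$ first tests the translate of \eqref{eq:fast} by $\zeta+z-x_0$. If this event occurs, select a witnessing path $\gamma_1$ by a deterministic rule. Let $x,y$ be its endpoints before translation, and put $r=s(x-x_0)$ and $r'=s(y_0-y)$. Both lie in $[0,\ell]$. The trial then looks for
\begin{itemize}
\item an $(r,w)$-crossing $\gamma_0$, translated by $\zeta$;
\item an $(r',w)$-crossing $\gamma_2$, translated by $\zeta+2z+\Delta-\lfloor r'u\rfloor$.
\end{itemize}
It succeeds if all three paths are found. The next trial is based at $\zeta'=\zeta+3z+\Delta$ after a success, and at $\zeta'=\zeta+3z$ after a failure.

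Choose $i$ with $|\pi_i(z)|\ge20Kw$. The search for $\gamma_j$ examines only edges in the slab $\{x\mid|\pi_i(x-\zeta-jz)|\le6Kw\}$. Over the whole sequence of trials, the centers of these slabs move monotonically in the coordinate $\pi_i$, by at least $16Kw$ each time. So the slabs are pairwise disjoint. By admissibility, each trial succeeds with conditional probability at least $q_2$ given the earlier ones.

Start at $0$ and make $n=\lfloor w\rfloor$ trials. Put $k=\lceil q_2n/2\rceil$, and declare every trial after the $k$-th success a failure. By the Chernoff bound, with probability at least $1-e^{-q_2n/8}$ there are exactly $k$ successes. In that case the final base is the deterministic point
$$X=3nz+k\Delta.$$
For large $w$, all the bases and paths above lie within distance $w^{d+4}$ of $0$.

\smallskip
\underline{Step 3}: The cost of a trial.
In a successful trial, the paths $\gamma_0,\gamma_1,\gamma_2$ run, up to errors $O(w)$ at their endpoints,
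\begin{gather*}
\text{from $\zeta$ to $\zeta+ru$,}\qquad\text{from $\zeta+z+ru$ to $\zeta+z+\Delta-r'u$,}\\
\text{and from $\zeta+2z+\Delta-r'u$ to $\zeta+2z+\Delta$.}
\end{gather*}
Thus they lead from $\zeta$ to $\zeta'$ with four gaps. One gap has displacement $O(w)$, and the other three have displacement $z+O(w)$.

Let $\mathcal U$ be the event that
$$R_x\le w\quad\text{and}\quad\tw(x,y)\le\mu(y-x)+q_2w/2$$
whenever $|x|\le w^{d+4}$ and $|y-x|\le(\Lambda+C)w$, where $C$ is large enough to cover the gaps. By Lemma~\ref{lem:reg}(ii) and (iv), $\P(\mathcal U^c)$ decays faster than any power of $w$.

On $\mathcal U$, consider the subadditive quantity $\tw(x,y)-h\cdot(y-x)$. Across each gap it is at most $O(w)$. By Lemma~\ref{lem:reg}(i) and $h\cdot u=1$, it is at most $O(w)$ across $\gamma_0$ and $\gamma_2$, and at most $(2-C_0)w$ across $\gamma_1$. Across a displacement of exactly $z$ it is at most $q_2w$. Therefore
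$$\tw(\zeta,\zeta')-h\cdot(\zeta'-\zeta)\le
\begin{cases}(C_1-C_0)w&\text{after a success,}\\ 3q_2w&\text{after a failure,}\end{cases}$$
where $C_1>0$ does not depend on $K$, $q$ or $C_0$. We take $C_0=C_1+8$.

\smallskip
\underline{Step 4}: Conclusion.
Outside an event whose probability $\eta$ decays faster than any power of $w$,
$$\tw(0,X)\le h\cdot X-8wk+3q_2wn\le\mu(X)-q_2wn\le\mu(X)-1.$$
By Lemma~\ref{lem:reg}(ii), $\E[\tw(0,X)^2]\le Cw^{2d+8}$. The Cauchy--Schwarz inequality gives
$$\E\,\tw(0,X)-\mu(X)\le-(1-\eta)+Cw^{d+4}\sqrt\eta<0$$
for large $w$. This contradicts Lemma~\ref{lem:reg}(iii).
\end{proof}

\begin{lem}\label{lem:boot}
Let $A=10C_0$ and $K\ge1$, and let $w$ be sufficiently large depending on $K$. If $(\ell,w)$ is admissible and $w\le\ell\le w^{d+2}$, then $(K\ell,Aw)$ is admissible.
\end{lem}

\begin{proof}
Put $\theta=2C_0w$, so that $Aw=5\theta$. Suppose that, for some $r\le K\ell$, an $(r,5\theta)$-crossing exists with probability less than $p_0$. Then $r>5\theta$.

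Tile $\R^d$ by the grid of translates of $\{0\le s<r,\ 0\le\pi_i<\theta\text{ for all }i\}$. We call the tiles cells, and we name each cell by a lattice point $\zeta$ in it. A \emph{piece} from the cell $\zeta$ is a self-avoiding path that starts at a point $x$ of the cell and ends at its first point outside $x+Q(3r,2\theta)$. It lies in $\zeta+Q(5r,4\theta)$. Let $Y_\zeta$ be the minimum of $D(\gamma)/\theta$ over the pieces from $\zeta$.

Let $\G_\zeta$ be the translate by $\zeta$ of $\G(\max\{5K,8C_0\},\ell,w)$. By Lemma~\ref{lem:gain}, $\P(\G_\zeta^c)\le p_0$. On $\G_\zeta$, every sub-path of a piece from $\zeta$, from $x$ to $y$ say, has excess at least $\|\pi(y-x)\|-\theta/2$.

\smallskip
\underline{Step 1}: $\P(Y_\zeta\le1)\le2p_0$.
Suppose that $\G_\zeta$ holds and that a piece from $\zeta$, from $x$ to $y$, has excess at most $\theta$. Then $\|\pi(y-x)\|\le3\theta/2$ and $s(y-x)\ge-\theta$. Since $y\notin x+Q(3r,2\theta)$, it follows that $s(y-x)>3r$. So $s(\cdot-\zeta)$ passes from below $r$ to above $2r$ along the piece.

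Take the first point of the piece at which $s(\cdot-\zeta)\ge2r$, and the last earlier point at which $s(\cdot-\zeta)\le r$. The sub-path between them has excess at most $2\theta$, because each of the two discarded parts has excess at least $-\theta/2$. Its passage time is thus at most $r+2\theta+C$. Hence it is an $(r,5\theta)$-crossing translated by the deterministic vector $\zeta+\lfloor ru\rfloor$. Such a crossing exists with probability less than $p_0$.

\smallskip
\underline{Step 2}: $\P(Y_\zeta\le-j)\le p_0^j$ for integers $j\ge1$.
Follow a piece of excess at most $-j\theta$. Cut it whenever the excess accumulated since the previous cut falls below $-\theta/2$. The overshoot is at most $C<\theta/2$, so at least $j$ cuts are made. This gives $j$ edge-disjoint paths, each of which certifies $\G_\zeta^c$. Now apply (BK).

\smallskip
\underline{Step 3}: Long paths have linear excess.
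Label a piece $\gamma$ by the least integer $j\ge0$ with $D(\gamma)>(1-j)\theta$. A piece from $\zeta$ with label $j\ge1$ certifies the event $\{Y_\zeta\le2-j\}$. By Steps 1 and 2, this event has probability at most $(2p_0)^{j/3}$.

Suppose that a self-avoiding path from $0$ consists of $k$ consecutive pieces and has excess at most $k\theta/2$. Then its labels satisfy $j_1+\dots+j_k\ge k/2$. There are at most $9^{dk}$ possible sequences of cells, and the pieces are edge-disjoint. By (BK) and $(2p_0)^{1/6}\le1/2$, such a path exists with probability at most
$$9^{dk}\sum_{j_1+\dots+j_k\ge k/2}(2p_0)^{(j_1+\dots+j_k)/3}\le9^{dk}(2p_0)^{k/12}\,2^k=2^{-k}.$$

For large $N$, an optimal path from $0$ to $\lfloor Nu\rfloor$ splits into $k\ge N/(5r)$ pieces and a remainder of excess at least $-3r$. So, with probability tending to one as $N\to\infty$,
$$t(0,\lfloor Nu\rfloor)\ge N+\frac{N\theta}{10r}-3r-C.$$
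This contradicts $\mu(u)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Take $K=A^{d+3}$ and a large $w_0$. Start from the admissible pair $(w_0,w_0)$, and apply Lemma~\ref{lem:boot} as long as $\ell\le w^{d+2}$. Each application multiplies $\ell/w^{d+2}$ by $A$. Hence there are arbitrarily large $w$ for which $(\ell,w)$ is admissible with $\ell=w^{d+2}$. Along these $w$, Lemma~\ref{lem:gain} gives
\begin{equation}\label{eq:small}
\P(\G(2,\ell,w)^c)\to0.
\end{equation}

We first show that crossings contain many heavy edges. Let $t^+$ be the passage time for the weights $\tau_e+\mathbf 1\{\tau_e>\alpha_2\}$. These weights have a useful distribution, and they have the same heavy edges as $\tau$. With probability tending to one, all lattice points $x\in Q(w,w)$ and $y\in\ell u+Q(w,w)$ satisfy
$$t^+(x,y)\ge t(x,y)+c\ell\quad\text{and}\quad t(x,y)\ge\tw(0,\lfloor\ell u\rfloor)-Cw\ge\ell-o(\ell).$$
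The first bound follows from (J) for the new weights and a union bound. The second follows from Lemma~\ref{lem:reg}(i)--(iii). A self-avoiding path $\gamma$ has $t^+(\gamma)-t(\gamma)$ heavy edges. So, with probability at least $p_0/2$, there is a self-avoiding $(\ell,w)$-crossing $\gamma$ with at least $c\ell$ heavy edges. It satisfies $D(\gamma)\le3w$.

Let $n\le C\ell w^{d-1}$ be the number of edges in $Q(2\ell,2w)$. Mark each of them independently with probability $\rho=n^{-1/2}$. Replace the weight of every marked edge with $\tau_e>\alpha_1$ by an independent sample from $F$ conditioned on $[0,\alpha_1]$. No weight increases, and each marked heavy edge loses at least $\delta$. Given $\tau$, the number of marked heavy edges of $\gamma$ is binomial with mean at least $c\ell\rho\ge cw^{3/2}$. So for large $w$, with probability at least $p_0/4$, the new excess of $\gamma$ is less than $-C_0w$. In that case $\G(2,\ell,w)$ fails for the new weights.

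The law of the new weights has density
$$\prod_{e\subset Q(2\ell,2w)}\big(1-\rho+\rho\,p_1^{-1}\mathbf 1\{\tau_e\le\alpha_1\}\big)$$
with respect to the original law. The second moment of this density is $(1+\rho^2(p_1^{-1}-1))^n\le e^{1/p_1}$. By the Cauchy--Schwarz inequality,
$$\P(\G(2,\ell,w)^c)\ge e^{-1/p_1}(p_0/4)^2,$$
which contradicts \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The unit sphere of the dual norm is the union of the sets $\partial\mu(u)$ over the extreme points $u$ of $\mathbb B$. Each is convex of dimension at most $d-2$, so countably many cannot cover it.

Next, the span of $\partial\mu(u)-\partial\mu(u)$ is a proper subspace of $u^\perp$. It is invariant under the lattice symmetries that fix $u$. If $u$ lies on an axis or on the main diagonal, or if $d=2$, these symmetries act irreducibly on $u^\perp$. Then $\partial\mu(u)$ is a single point, so $\mu$ is differentiable at $u$.
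\end{proof}

\subsection{Finite sets of Busemann functions}\label{sec:resample}
\begin{prop}\label{prop:finite}
Let $v,v'\in\Z^d$. Almost surely, if $\Bus_v$ is finite, then $\Bus_v\subset\Bus_{v'}$.
\end{prop}

Put $a(x)=t(v',x)-t(v,x)$. This function is bounded, and it is non-increasing along every $\Gamma\in\I(v)$.

\begin{Def}
A geodesic $\Gamma\in\I(v)$ is \emph{settled at $n$} if $a(\Gamma[i])=a(\Gamma[n])$ for all $i\ge n$.
\end{Def}
If $\Gamma$ is settled at $n$, then $b_\Gamma\in\Bus_{v'}$. Indeed, follow an optimal path from $v'$ to $\Gamma[n]$ until it first meets $(\Gamma[i])_{i\ge n}$, and then follow $\Gamma$. The result belongs to $\I(v')$. It therefore suffices to show, for each fixed $m\in\N$, that the event
$$\mathcal A=\{\sharp\Bus_v\le m,\text{ and some $\Gamma\in\I(v)$ is not settled at any $n$}\}$$
has probability zero.

Let $S_n=\sharp\{b_\Gamma\mid\Gamma\in\I(v)\text{ is settled at }n\}\in\{0,1,\dots,\infty\}$, and let
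$$\mathcal E_n=\Big\{S_n\le m\text{ and }S_n<\sup_lS_l\Big\}.$$
Since $S_n$ is non-decreasing, each configuration lies in only finitely many of the events $\mathcal E_n$. Hence
\begin{equation}\label{eq:En}
\lim_{n\to\infty}\P(\mathcal E_n)=0.
\end{equation}

\begin{Def}
An edge $e$ is \emph{$k$-pivotal} if the set
$$\{b_\Gamma\mid\Gamma\in\I(v),\ e\text{ is not among the first $C_*k$ edges of }\Gamma\}$$
has at most $m$ elements and is not all of $\Bus_v$.
\end{Def}
Choose $\min\{m+1,\sharp\Bus_v\}$ geodesics in $\I(v)$ with different Busemann functions. Every $k$-pivotal edge is among the first $C_*k$ edges of one of them. Thus
\begin{equation}\label{eq:piv}
\sharp\{e\mid e\text{ is $k$-pivotal}\}\le(m+1)C_*k.
\end{equation}

\begin{Def}
A heavy edge $e=\{y,z\}$ is an \emph{$(n,k)$-candidate} if $\sharp\Bus_v\le m$, and there are $\Gamma\in\I(v)$ and $j$ with $y=\Gamma[j]$ and $z=\Gamma[j+1]$ such that:
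\begin{enumerate}
\item[(a)] every optimal path from $v$ to $y$ or to $z$ has fewer than $C_*k$ edges;
\item[(b)] $a(y)-\lim_ia(\Gamma[i])<\delta$;
\item[(c)] $a(y)\ne a(x)$ whenever $|x-v|\le n$;
\item[(d)] $t(o,x)<\min\{t(o,y),t(o,z)\}$ whenever $|x-v|\le n$ and $o\in\{v,v'\}$.
\end{enumerate}
\end{Def}

\begin{lem}\label{lem:mod}
Let $e$ be an $(n,k)$-candidate for $\tau$. Let $\tau^*$ be obtained from $\tau$ by replacing $\tau_e$ with a value $\tau^*_e\le\alpha_1$. Then, for $\tau^*$, the edge $e$ is $k$-pivotal and $\mathcal E_n$ holds.
\end{lem}

\begin{proof}
A star marks objects defined from $\tau^*$. Put $\lambda=\tau_e-\tau_e^*>\delta$. For all $x,x'$,
\begin{equation}\label{eq:new}
t^*(x,x')=\min\{t(x,x'),\ t(x,y)+\tau_e^*+t(z,x'),\ t(x,z)+\tau_e^*+t(y,x')\}.
\end{equation}
In particular $t-\lambda\le t^*\le t$. A $\tau^*$-optimal path that avoids $e$ is also $\tau$-optimal.

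\smallskip
\underline{Step 1}: $\Gamma\in\I^*(v)$, and $a^*(\Gamma[i])=a(y)$ for all $i>j$.
The initial segments of $\Gamma$ that contain $e$ lose $\lambda$, which is the largest possible amount. So they remain optimal, and $t^*(v,\Gamma[i])=t(v,\Gamma[i])-\lambda$ for $i>j$. By \eqref{eq:new},
$$t^*(v',\Gamma[i])=t(v,\Gamma[i])+\min\{a(\Gamma[i]),\ a(y)-\lambda,\ a(z)+\tau_e+\tau_e^*\}.$$
By (b) and $a(z)\ge a(\Gamma[i])$, the minimum equals $a(y)-\lambda$.

\smallskip
\underline{Step 2}: The geodesics in $\I^*(v)$ that avoid $e$ have at most $m$ Busemann functions for $\tau^*$, and none of these is $b^*_\Gamma$.
For $b\in\Bus_v$ put
$$g_b(x)=\min\{b(x),\ t(x,y)+\tau_e^*+b(z),\ t(x,z)+\tau_e^*+b(y)\}.$$
If $\Gamma_1\in\I(v)\cap\I^*(v)$ and $b=b_{\Gamma_1}$, then \eqref{eq:new} gives $b^*_{\Gamma_1}=g_b-g_b(0)$. Every $\Gamma_1\in\I^*(v)$ that avoids $e$ belongs to $\I(v)$, so the first assertion follows.

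Suppose that such a $\Gamma_1$ has $b^*_{\Gamma_1}=b^*_\Gamma$, and now let $b=b_\Gamma$. By Step 1, $g_b(v)=b(v)-\lambda$. Since $g_b$ differs from $b^*_{\Gamma_1}$ by a constant,
$$g_b(\Gamma_1[i])=g_b(v)-t^*(v,\Gamma_1[i])=b(v)-\lambda-t(v,\Gamma_1[i]).$$
This tends to $-\infty$, whereas the last two terms in the definition of $g_b$ are bounded below. So for large $i$ we have $g_b(\Gamma_1[i])=b(\Gamma_1[i])\ge b(v)-t(v,\Gamma_1[i])$, a contradiction.

\smallskip
\underline{Step 3}: If $\Gamma_1\in\I^*(v)$ contains $e$, then $e$ is among its first $C_*k$ edges, and $\Gamma_1$ is not settled at $n$ for $\tau^*$.
The part of $\Gamma_1$ before $e$ is $\tau$-optimal, so the first assertion follows from (a). By (d), we have $a^*(x)=a(x)$ for $|x-v|\le n$, and also $|z-v|>n$. Thus $\Gamma_1$ visits $z$ after step $n$. By (c) and Step 1,
$$a^*(\Gamma_1[n])=a(\Gamma_1[n])\ne a(y)=a^*(z).$$

\smallskip
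Steps 2 and 3 show that $e$ is $k$-pivotal for $\tau^*$, that $S_n^*\le m$, and that $b_\Gamma^*$ is not counted in $S_n^*$. By Step 1, it is counted in $S^*_l$ for large $l$. So $\mathcal E_n$ holds for $\tau^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Fix $n$. On $\mathcal A$, take $\Gamma\in\I(v)$ that is never settled. The sequence $a(\Gamma[j])$ stays strictly above its limit, so (b) and (c) hold for all large $j$. By (K), so does (d).

Consider the part of $\Gamma$ up to its first point at distance $k$ from $v$. By (J) and the Borel--Cantelli lemma, almost surely it has at least $\beta k$ heavy edges for all large $k$. By Lemma~\ref{lem:reg}(v), they all satisfy (a). Fatou's lemma gives
$$\liminf_{k\to\infty}\frac1k\sum_e\P(e\text{ is an $(n,k)$-candidate})\ge\beta\,\P(\mathcal A).$$
Resampling one weight preserves the law of $\tau$, and the new value is at most $\alpha_1$ with probability $p_1$. So Lemma~\ref{lem:mod} and \eqref{eq:piv} give
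\begin{align*}
p_1\sum_e\P(e\text{ is an $(n,k)$-candidate})&\le\sum_e\P(\{e\text{ is $k$-pivotal}\}\cap\mathcal E_n)\\
&\le(m+1)C_*k\,\P(\mathcal E_n).
\end{align*}
Hence $p_1\beta\,\P(\mathcal A)\le(m+1)C_*\P(\mathcal E_n)$ for every $n$. By \eqref{eq:En}, $\P(\mathcal A)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By stationarity it is enough to treat $v=0$. Suppose that $\Bus_0$ is finite with positive probability. By ergodicity, almost surely some $\Bus_v$ is finite. By Proposition~\ref{prop:finite}, all the finite sets $\Bus_v$ are equal. Call this non-empty finite set $\Bus$. Up to additive constants, its elements are translated along with the configuration.

\smallskip
\underline{Step 1}: Almost surely, each $b\in\Bus$ has a vector $h_b\in\R^d$ such that
\begin{equation}\label{eq:lin}
\lim_{n\to\infty}b(\widetilde{ny})/n=h_b\cdot y\le\mu(y)\quad\text{for all }y\in\Z^d.
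\end{equation}
Given $\tau$, choose $b$ uniformly from $\Bus$, and put $B(x,y)=b(\tilde y)-b(\tilde x)$. The field $B$ is stationary and additive, and $|B|\le\tw$. By the ergodic theorem, $B(0,ny)/n$ converges almost surely and in $L^1$ to a limit $L(y)$. By Lemma~\ref{lem:reg}(iii), $L(y)\le\mu(y)$. For each $z\in\Z^d$,
$$\E|B(z,z+ny)-B(0,ny)|\le2\,\E\,\tw(0,z),$$
so $L(y)$ is invariant under all shifts. Hence $B(ny,ny+ny')/n-L(y')$ has the same law as $B(0,ny')/n-L(y')$, and it tends to $0$ in $L^1$. It follows that $L(y+y')=L(y)+L(y')$. Since each element of $\Bus$ is chosen with positive probability, \eqref{eq:lin} follows.

\smallskip
\underline{Step 2}: For $y\in\Z^d\setminus\{0\}$, put
$$H(y)=\limsup_{k\to\infty}\big(\tw(y,-ky)-\tw(0,-ky)\big).$$
Then $H(ny)/n\to\mu(y)$ in $L^1$.
This is the averaging argument of \cite{GM05,Hof05}. The $k$-th difference is bounded in absolute value by $\tw(0,y)$. Its mean is $\E\,\tw(0,(k+1)y)-\E\,\tw(0,ky)$, and the Ces\`aro averages of these means tend to $\mu(y)$. By Fatou's lemma, $\E H(y)\ge\mu(y)$. Thus $\tw(0,ny)-H(ny)$ is non-negative and has mean at most $\E\,\tw(0,ny)-n\mu(y)$. Lemma~\ref{lem:reg}(iii) now gives the claim.

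\smallskip
\underline{Step 3}: Almost surely, $H(y)\le t(0,\tilde0)+\sup_{b\in\Bus_0}b(\tilde y)$.
Put $z_k=\widetilde{-ky}$. By Lemma~\ref{lem:reg}(i) and (ii), $|z_k|\to\infty$. Take a subsequence that realizes the upper limit and along which optimal paths from $0$ to $z_k$ converge to some $\Gamma\in\I(0)$. For fixed $i$ these paths eventually pass through $\Gamma[i]$, and then
$$t(\tilde y,z_k)-t(\tilde0,z_k)\le t(0,\tilde0)+t(\tilde y,\Gamma[i])-t(0,\Gamma[i]).$$
Let $k\to\infty$ and then $i\to\infty$.

\smallskip
On the event that $\Bus_0$ is finite, we have $\Bus_0=\Bus$. Apply Step 3 to $ny$, divide by $n$, and use Steps 1 and 2. Almost surely on this event,
$$\mu(y)=\max_{b\in\Bus}h_b\cdot y\quad\text{for all }y\in\Z^d.$$
By homogeneity and continuity, the same holds on $\R^d$. So $\mathbb B$ is a polytope, contrary to Theorem~\ref{thm:shape}.\qed

\section{Appendix}
\subsection{Proof of Lemma~\ref{lem:reg}}
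Call an edge open if $\tau_e\le M$, and closed otherwise. A \emph{hole} is a connected component of $\Z^d\setminus\CC$. For $x\in\CC$ let $V_x=\{x\}$. For $x\notin\CC$ let $V_x$ be the set of points of $\CC$ adjacent to the hole of $x$. In both cases $\tilde x\in V_x$. Put
$$\rho_x=\sup_{y\in V_x}|y-x|,\qquad R_x=\rho_x+\sup_{y,z\in V_x}t(y,z).$$

A hole and its complement are both connected, and all the edges between them are closed. These edges form a connected set when two edges of a common unit square are declared adjacent \cite{Tim13}. If $M$ is large, closed edges are rare, and the Peierls argument shows that all holes are finite and that
\begin{equation}\label{eq:hole}
\P(\rho_0>r)\le Ce^{-cr}.
\end{equation}
Note that the hole of $x$ lies within distance $\rho_x$ of $x$.

\smallskip
(i) If a path from $x$ to $y$ meets $\CC$, then its first point in $\CC$ lies in $V_x$ and its last one lies in $V_y$. If it does not meet $\CC$, then $V_x=V_y$. The bound follows in both cases.

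\smallskip
(ii) By \cite[Theorem 1.1]{AP96}, the probability that $x,y\in\CC$ and that they are not joined by an open path with at most $C|x-y|$ edges is at most $Ce^{-c|x-y|}$. Let $r\ge1$. By \eqref{eq:hole}, outside an event of probability $Ce^{-cr}$ there is $z\in\CC$ with $3r\le|z|\le6r$. Passing through such a point and using a union bound, we get
$$\P\big(t(x,y)>Cr\text{ for some }x,y\in\CC\text{ with }|x|,|y|\le2r\big)\le Ce^{-cr}.$$
Together with \eqref{eq:hole}, this proves (ii).

\smallskip
(iii) By the subadditive ergodic theorem, $\tw(0,nx)/n$ converges in $L^1$ to $\inf_n\E\,\tw(0,nx)/n$. The limit is $\mu(x)$, because $|t(x,y)-\tw(x,y)|\le t(x,\tilde x)+t(y,\tilde y)$ is tight. By (ii), $\E\,\tw(x,y)\le C|x-y|$. Approximating by finitely many rational directions then makes the convergence uniform in the direction.

\smallskip
(iv) In this part the constants may depend on $\e$. Let $0<|x|\le n$. For a large fixed $L$, put
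$$k=\lceil|x|/L\rceil,\qquad x_i=\lfloor ix/k\rfloor,\qquad X_i=\tw(x_i,x_{i+1})\quad(0\le i<k).$$
By (iii), we can choose $L$, depending only on $\e$, so that $\E X_i\le\mu(x/k)+\e L/4$. Then $\tw(0,x)\le\sum_iX_i$, and $\sum_i\E X_i\le\mu(x)+\e n/2$ for large $n$.

Let $r=n^{1/4}$, and let $U_i$ be the ball of radius $r$ about $x_i$. Define $X_i'$ like $X_i$, with three changes. Replace $\CC$ by the set of points of $U_i$ whose open cluster has diameter at least $r$, use only paths in $U_i$, and truncate the result at $r$. If there is no such point, put $X_i'=r$. For large $n$, we have $X_i'=X_i$ provided that
\begin{itemize}
\item $\rho_y\le\sqrt r$ for all $y\in U_i$;
\item $X_i\le\sqrt r$;
\item no self-avoiding path starting in $U_i$ has at least $r/2$ edges and passage time at most $\sqrt r$.
\end{itemize}
By \eqref{eq:hole}, (ii) and (K), $\P(X_i'\ne X_i)\le Ce^{-c\sqrt r}$. In particular, $\sum_i\E X_i'\le\sum_i\E X_i+1$ for large $n$.

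The variable $X_i'$ depends only on edges within distance $3r$ of $x_i$. So the $X_i'$ split into $O(r)$ families, each consisting of $O(n/r)$ independent variables with values in $[0,r]$. Hoeffding's inequality, applied to each family, gives
$$\P\Big(\sum_i(X_i'-\E X_i')>\e n/4\Big)\le Cr\,e^{-cn/r^3}=Cr\,e^{-cr}.$$
This proves (iv).

\smallskip
(v) By \eqref{eq:hole}, (ii) and the Borel--Cantelli lemma, the following hold almost surely for all large $k$. First, $(2\rho_x+1)^d\le k$ whenever $|x|\le k$. Second, $t(0,y)\le t(0,\tilde0)+\tw(0,y)\le Ck$ for all $y\in\CC$ with $|y|\le2k$.

Take an optimal path from $0$ to $x$, where $|x|\le k$. If it avoids $\CC$, it lies in the hole of $x$ and has at most $k$ edges. Otherwise its last point $y$ in $\CC$ lies in $V_x$. The part after $y$ has at most $k$ edges. The part before $y$ has passage time at most $Ck$. By (K) and the Borel--Cantelli lemma, it has $O(k)$ edges for large $k$.\qed

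\end{document}
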